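# The Parisi order parameter of finite dimensional Ising spin glasses from out of equilibrium dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The decay of the autocorrelation after a quench gives one number, the Edwards-Anderson order parameter. We prove that a small change of protocol gives the whole Parisi function. After a long waiting time one applies a weak random field $h$ and a memory field $x\beta h^2/2$ that attracts the spins to their values at that time. The autocorrelation then relaxes to the equilibrium $q(x)$, and the response to the static fluctuation-dissipation function $S(q(x))$. We also prove that the usual fluctuation-dissipation curve lies on or below $S$, uniformly in time, and we identify the difference. The results hold in every dimension for the $\pm J$ or Gaussian model with arbitrarily weak generic multi-spin couplings. Stochastic stability is not assumed.

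## 1. Introduction

Spin glasses cannot be equilibrated at low temperature, yet the competing theories of their ordered phase concern an equilibrium object, the overlap distribution $P$. It is therefore important to know how much of $P$ can be recovered out of equilibrium.

Pérez Gaviro, Ruiz-Lorenzo and Tarancón [1] simulated the three dimensional $\pm J$ model. They extracted $q_{\rm EA}$ from a double limit of the autocorrelation, and compared it with the value that the droplet theory infers from the long time magnetization. They then read their fluctuation-dissipation (FD) curves as evidence of replica symmetry breaking, assuming stochastic stability.

This reading rests on the argument of Franz, Mézard, Parisi and Peliti [2], which relates the FD ratio of Cugliandolo and Kurchan [3] to $P$ by adding weak multi-spin couplings. Besides stochastic stability, it assumes that the FD ratio exists and that correlations and responses factorize uniformly in time. The relation has since been tested in much longer simulations [4], and extended under the same kind of hypotheses [5]. Static stability and ultrametricity properties are known rigorously for short range models [6, 7], but we know of no published proof that $P$ can be read from the dynamics.

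In the first part of this paper we prove that it can. We give a protocol whose long time autocorrelation is the Parisi function $q(x)$, for any prescribed $x$. The top of $P$ and the droplet estimate of [1] correspond to the two ends of this family of measurements. In the second part we study the FD curve at all times and prove that the static curve is an upper bound for it.

Several ideas are borrowed. A coupling to a reference configuration defines the Franz-Parisi potential [8], and weak couplings between replicas were used to break replica symmetry in [9]. Franz and Virasoro [10] gave a heuristic free energy argument for the response in one-step mean field models, in the order of limits used here. That local correlations and responses follow a common curve was observed in [11]. Our proofs adapt Holley's free energy method [12], a convexity argument of Lanford and Robinson [13], the Ghirlanda-Guerra identities [14] and Panchenko's duplication argument [15].

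## 2. The model and the protocol

Let $\sigma_i=\pm1$ for $i\in\mathbb Z^d$, and write $\sigma_A=\prod_{i\in A}\sigma_i$. The family $\mathcal A$ consists either of all finite nonempty sets (the model in a field) or of those of even size (the model in zero field). At any temperature $T=1/\beta>0$ the Hamiltonian is given by

$$-\beta\mathcal H=\sum_{A\in\mathcal A}X_A\sigma_A,\qquad X_A=\beta J_A+a_Ag_A .\tag{1}$$

The $J_A$ are independent $\pm1$ or Gaussian variables on nearest neighbour pairs, and vanish otherwise. The $g_A$ are independent standard Gaussians. The amplitudes $a_A>0$ are translation invariant and satisfy $\sum_{A\ni0}|A|a_A<\infty$. This sum may be as small as we wish. We write $\omega=(J,g)$, and $\mathbb E$ averages over all randomness.

Let $\mu_\Lambda$ be the Gibbs measure in a cube $\Lambda$ with free boundary conditions, with average $\langle\cdot\rangle_\Lambda$. The pressure $p(a)=\lim|\Lambda|^{-1}\mathbb E\log Z_\Lambda$ is convex. We assume that it has a partial derivative in each amplitude, and define $r_A$ by

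$$\partial p/\partial a_A=a_A(1-r_A),\qquad r_\emptyset=1.$$

This assumption holds for almost every $a$. Indeed, if the amplitudes are drawn independently from intervals, it holds with probability one by convexity and Fubini's theorem.

**Overlaps.** Fix a finite family $\mathcal B\subset\mathcal A$, no two members being translates. Their translates are the *probed sets*. Inside an expectation, $B$ denotes a uniformly chosen member of $\mathcal B$. For a cube $W$, the window overlap $Q_W(\sigma,\sigma')$ is the average of $\sigma_{B+i}\sigma'_{B+i}$ over $B\in\mathcal B$ and $i\in W$.

Under a translation invariant law, $Q_W$ converges as $W\uparrow\mathbb Z^d$ to the *overlap* $Q$. Moreover $\mathbb EQ=\mathbb E\sigma_B\sigma'_B$, and

$$\mathbb EQ^k=\lim_W\ \underset{B_1,\dots,B_k}{\rm average}\ \mathbb E\sigma_A\sigma'_A,\qquad A=B_1\triangle\cdots\triangle B_k,\tag{2}$$

where the $B_j$ run over the probed sets of the window.

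The choice $\mathcal B=\{\{0\}\}$ gives the spin overlap, and the edges give the link overlap. In zero field, the pairs $\{0,z\}$ with $z\in\{1,\dots,n\}^d$ give the squared spin overlap as $n\to\infty$, by the ergodic theorem.

The *equilibrium overlap distribution* $P$ is the law of $Q_W$ for two independent samples of $\mu_\Lambda$, with the window placed at random, in the limit $\Lambda\uparrow\mathbb Z^d$ followed by $W\uparrow\mathbb Z^d$ [16]. By Gaussian integration by parts and convexity, the translation average of $\mathbb E\langle\sigma_A\rangle_\Lambda^2$ tends to $r_A$. Hence $P$ exists, and its moments are given by (2) with $r_A$ in place of $\mathbb E\sigma_A\sigma'_A$.

Let $q_{\min}$ and $q_{\max}$ be the ends of the support of $P$. The Parisi function and the static FD function are

$$q(x)=\inf\{q:P([-1,q])>x\},\qquad S(q)=\int_q^1P([-1,u])\,du=1-\int\max(q,u)P(du).$$

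The function $S$ is concave, and equals $1-q$ for $q\ge q_{\max}$.

**Protocol.** The infinite system starts from independent random spins and follows the continuous time heat-bath dynamics. At time $t_w$ we add to $\mathcal H$ the term

$$-\sum_{B\ \rm probed}\big(h\zeta_B+\varepsilon\,\sigma_B(t_w)\big)\sigma_B ,\tag{3}$$

with independent standard Gaussians $\zeta_B$. We measure

$$C(t)=\mathbb E\,\sigma_B(t_w)\sigma_B(t_w+t),\qquad \chi(t)=h^{-1}\,\mathbb E\,\zeta_B\,\sigma_B(t_w+t).$$

The usual FD experiment is the case $\varepsilon=0$.

As in the double limit of [1], we first send $t_w\to\infty$. We do so along any sequence for which the law of $(\omega,\sigma(t_w))$ converges, and call the limit $K$. Such sequences exist by tightness, and the results are the same for all of them. From now on $C$ and $\chi$ denote the limiting functions.

**Theorem 1.** *Let $x\in(0,1)$ be a continuity point of $q(\cdot)$, and take $\varepsilon=x\beta h^2/2$. Let $(C_h,\chi_h)$ be any limit point of $(C(t),\chi(t))$ as $t\to\infty$. Then*

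$$\lim_{h\to0}C_h=q(x),\qquad \lim_{h\to0}T\chi_h=S(q(x)).$$

*For $\varepsilon=0$ one has $\lim_{h\to0}(1-T\chi_h)=\int q\,P(dq)$.*

**Theorem 2.** *The FD curve satisfies*

$$\limsup_{h,\varepsilon\to0}\ \sup_{t\ge0}\ \big[T\chi(t)-S(C(t))\big]\le0 .\tag{4}$$

*More precisely, let $h,\varepsilon\to0$. If $t$ stays bounded, every limit point of $(C,T\chi)$ satisfies $C\ge q_{\max}$ and $T\chi=1-C=S(C)$. If $t\to\infty$ at any rate, every limit point has the form*

$$(C,T\chi)=\big(\mathbb EQ,\ \mathbb ES(Q)\big),\tag{5}$$

*where $Q$ is the overlap in a limit law of the pair $(\sigma(t_w),\sigma(t_w+t))$.*

## 3. Relaxation to equilibrium

In this section $Y$ is a translation invariant random field that contains $\omega$ and determines the interaction $X$. This interaction is (1), possibly with local terms such as (3) added. We say that $\sigma$ is *Gibbs given $Y$* if its conditional law is almost surely a Gibbs measure for $X$.

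A *limit* of finite volume laws means a weak limit of their joint laws with $Y$, after averaging over translations. The law of $Y$ is always fixed. Hence expectations converge for bounded functions that are measurable in $Y$ and local in the spins.

Let $H(\cdot|\cdot)$ be the relative entropy and $\theta_i$ the translations. Let $w_\Lambda$ be the sum of $|X_A|$ over the sets that meet both $\Lambda$ and its complement, so that $\mathbb Ew_\Lambda=o(|\Lambda|)$. The next lemma is the usual variational principle, in the form that we need. It applies equally to several replicas.

**Lemma 3.** *(a) Let $\sigma$ be Gibbs given $Y$, with invariant joint law. Then the conditional law of its restriction to $\Lambda$ has density at most $e^{2w_\Lambda}$ with respect to $\mu_\Lambda$. For local integrable $\varphi(Y,\sigma)$,*

$$|\Lambda|\,\mathbb E\varphi\le\mathbb E\log\Big\langle\exp\sum_i\varphi\circ\theta_i\Big\rangle_\Lambda+o(|\Lambda|),\tag{6}$$

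*the sum running over the terms that involve only spins of $\Lambda$.*

*(b) If random measures $\rho_\Lambda(\cdot|Y)$ satisfy $\mathbb EH(\rho_\Lambda|\mu_\Lambda)=o(|\Lambda|)$, then all their limits are Gibbs given $Y$.*

*Proof.* A boundary condition changes the exponent by at most $w_\Lambda$. This gives the density bound, and the entropy inequality then gives (6).

For (b), pack $\Lambda$ with translates of a fixed cube $\Delta$ along a sublattice. Reveal the spins cube by cube, the centre of each cube last. By the chain rule, the conditional relative entropies at the centres add up to at most $H(\rho_\Lambda|\mu_\Lambda)$. At a centre $i$, the conditional probability under $\mu_\Lambda$ differs from the heat-bath probability by at most $2\sum_{A\ni i,\,A\not\subset\Delta+i}|X_A|$.

Apply Pinsker's inequality and average over the $|\Delta|$ positions of the sublattice. In the limit, the one-site Gibbs equation holds against functions of $Y$ and of the other spins in $\Delta$, with an error that vanishes as $\Delta\uparrow\mathbb Z^d$. The one-site equations imply all the others [17, Theorem 1.33]. ∎

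An *$n$-state* is an invariant law of $(\omega,\sigma^1,\dots,\sigma^n)$ in which $\omega$ has its given law and each replica is Gibbs for (1) given $\omega$ and the other replicas. Lemma 3 has three consequences.

* It suffices that each replica be Gibbs given $\omega$ and the *preceding* replicas. The joint density is then at most $e^{2nw_\Lambda}$, and (b) applies.
* Conditioning an $n$-state on a translation invariant event $F$ gives an $n$-state. Indeed $F$ is independent of $\omega$ by ergodicity, so the density bound changes by a constant factor. The same is therefore true of ergodic components.
* By (6), $\mathbb Eg_A\sigma_A$ is a subgradient of $p$. Hence in every 1-state

$$\mathbb Eg_A\sigma_A=a_A(1-r_A).\tag{7}$$

**Locality of the dynamics.** Drive two heat-bath evolutions with the same random numbers. Let $d_i(t)$ be the probability, given $Y$, that they differ at $i$, and let $b_i$ bound the difference between their update rules there. With $c_{ij}=\sum_{A\ni i,j}|X_A|$, Gronwall's inequality gives $d(t)\le e^{tc}(d(0)+tb)$.

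We have $\|c_{ij}\|_k\le\sqrt k\,\bar c_{ij}$ for a deterministic matrix $\bar c$ with bounded row sums. Hölder's inequality then yields

$$\sum_j\|(e^{tc})_{0j}\|_2\le\sum_{k\ge0}\frac{({\rm const}\cdot t\sqrt k)^k}{k!}<\infty .$$

Thus, on bounded time intervals, the dynamics in $\Lambda$ converges to an infinite volume dynamics, whether the exterior is free or frozen. The limit is continuous in $h$ and $\varepsilon$, and is approximately local in $Y$ and in the initial condition. In particular $C$ and $\chi$ converge as $t_w\to\infty$ along our sequence. Gibbs measures are reversible, because they are so for the dynamics with frozen exterior.

**Lemma 4.** *Include the initial configuration in $Y$, and let $\rho_t$ be the conditional law at time $t$ of the dynamics in $\Lambda$. Then $\limsup_\Lambda|\Lambda|^{-1}\mathbb EH(\rho_t|\mu_\Lambda)\to0$ as $t\to\infty$, uniformly in $|h|,|\varepsilon|\le1$.*

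*Proof.* Put $H_t=H(\rho_t|\mu_\Lambda)$. Then $\mathbb EH_0=O(|\Lambda|)$ and $-dH_t/dt=\sum_iI_i$, where $I_i\ge0$ is the entropy production at site $i$.

Cut $\Lambda$ into cubes $\Delta$ of side $\ell$. Let $H_\Delta$ be the mean relative entropy of the conditional laws of $\rho_t$ and $\mu_\Lambda$ in $\Delta$, given the other spins. Comparing $\mu_\Lambda$ with $\prod\mu_\Delta$ and using the subadditivity of entropy, we get

$$H_t\le\sum_\Delta(H_\Delta+4w_\Delta).$$

Let $U_\Delta=\sum_{A\cap\Delta\ne\emptyset}|X_A|$. If $U_\Delta\le u$, the logarithmic Sobolev inequality for a finite chain gives $H_\Delta\le c(\ell,u)\sum_{i\in\Delta}I_i$. In all cases $H_\Delta\le\ell^d\log2+2U_\Delta$.

Given $\delta>0$, choose first $\ell$ and then $u$ large. For large $\Lambda$ we obtain $\mathbb EH_t\le\delta|\Lambda|-c_\delta\,d\,\mathbb EH_t/dt$. Since $H_t$ decreases, integration gives $\mathbb EH_t\le\delta|\Lambda|+c_\delta\mathbb EH_0/t$. ∎

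By Lemma 3(b) and a diagonal argument, every limit point of the dynamics as $t\to\infty$ is Gibbs given $Y$. In particular $K$ is a 1-state.

If $h,\varepsilon\to0$ at the same time, the limit is Gibbs for the interaction (1) given $Y$. This is because removing (3) from $\mu_\Lambda$ changes the entropy density by $O(|h|+|\varepsilon|)$.

## 4. Characterizing the overlaps

The states produced by the dynamics do not come with a finite volume Gibbs measure. We first show that one can nevertheless integrate by parts in them. A *test function* is a bounded continuous function of finitely many coordinates, with bounded continuous derivatives $\partial_A=\partial/\partial g_A$.

**Lemma 5.** *Every $n$-state can be extended by configurations $\gamma^1,\dots,\gamma^n$ with the following properties. Given $(\omega,\sigma^1,\dots,\sigma^l)$, the configuration $\gamma^l$ is independent of everything else. The law of $(\omega,\sigma^1,\dots,\sigma^l,\gamma^l)$ is an $(l+1)$-state, symmetric under $\sigma^l\leftrightarrow\gamma^l$. For test functions $f(\omega,\sigma^1,\dots,\sigma^n)$,*

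$$\mathbb Eg_Af=\mathbb E\partial_Af+a_A\sum_{l=1}^n\mathbb Ef\,(\sigma^l_A-\gamma^l_A).\tag{8}$$

*Proof.* We use induction on $n$, with $Y=(\omega,\sigma^1,\dots,\sigma^{n-1})$. For test functions of $Y$ we know that $\mathbb Eg_Af=\mathbb E\partial_Af+a_A\mathbb EfL_A$, where $L_A=\sum_{l<n}\mathbb E[\sigma^l_A-\gamma^l_A|Y]$ is bounded.

Call an invariant law of $(Y,\sigma,\gamma)$ *good* if the pair $(\sigma,\gamma)$ is symmetric and Gibbs given $Y$, and if

$$\mathbb Eg_Af=\mathbb E\partial_Af+a_A\mathbb Ef\,(L_A+\sigma_A-\gamma_A)\tag{9}$$

for all $A$ and all test functions $f(Y,\sigma)$. The good laws form a compact convex set. We must show that the law of $(Y,\sigma^n)$ is a marginal of one of them. By the Hahn-Banach theorem it suffices to find, for each test function $\varphi$, a good law with $\mathbb E\varphi(Y,\sigma)\ge\mathbb E\varphi(Y,\sigma^n)$.

Sample $\sigma$ and $\gamma$ independently from $\mu_\Lambda$ tilted by $\exp(\lambda\sum_i\varphi\circ\theta_i)$. Take a limit as $\Lambda\uparrow\mathbb Z^d$ and then $\lambda\downarrow0$. Let $\Phi(\lambda)$ be the expected logarithm of the normalizing factor. By (6) and convexity,

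$$\lambda|\Lambda|\,\mathbb E\varphi(Y,\sigma^n)\le\Phi(\lambda)+o(|\Lambda|)\le\lambda\Phi'(\lambda)+o(|\Lambda|).$$

So the limit satisfies the required inequality. It is Gibbs by Lemma 3(b).

Finally, the tilted average $\langle f\rangle$ is a test function of $Y$. For $A\subset\Lambda$,

$$\partial_A\langle f\rangle=\langle\partial_Af\rangle+a_A\langle f(\sigma)(\sigma_A-\gamma_A)\rangle+O(\lambda).$$

The error is uniform in $\Lambda$, because only boundedly many translates of $\varphi$ involve $g_A$. The induction hypothesis now gives (9) in the limit. ∎

Take $f=\sigma^n_A$ in (8) and use (7). This gives

$$\sum_{l\le n}\mathbb E\sigma^n_A\gamma^l_A=r_A+\sum_{l<n}\mathbb E\sigma^n_A\sigma^l_A,$$

which also holds for $A=\emptyset$. By (2) we obtain an identity of Ghirlanda-Guerra type, valid in every $n$-state:

$$\sum_{l\le n}{\rm Law}\,Q(\sigma^n,\gamma^l)=P+\sum_{l<n}{\rm Law}\,Q(\sigma^n,\sigma^l).\tag{10}$$

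For $n=1$ we need slightly more, namely that

$$Q(\sigma^1,\gamma^1)\ \text{has law }P\text{ and is independent of }(\omega,\sigma^1).\tag{11}$$

To see this, let $F$ be an invariant event of $(\omega,\sigma^1)$. Its indicator is an $L^2$ limit of translation averages of test functions, and we can take the averages so long that their $\partial_A$ derivatives tend to zero. So (8) holds for $f=\mathbf 1_F\sigma^1_A$. Also (7) holds conditionally on $F$. Thus the overlap has law $P$ given $F$. Its conditional law given $(\omega,\sigma^1)$ is translation invariant, and therefore equals $P$.

**Duplication.** Suppose that $P([-1,r])>0$ and that almost surely $Q(\sigma^n,\sigma^l)\le r$ for all $l<n$. By (10), the event $Q(\sigma^n,\gamma^n)>r$ has probability at most $P((r,1])<1$. Conditioning on its complement gives an $(n+1)$-state with $Q(\sigma^n,\gamma^n)\le r$.

We call $\gamma^n$ a *duplicate* of $\sigma^n$. The joint law of either one with $(\omega,\sigma^1,\dots,\sigma^{n-1})$ is invariant and absolutely continuous with respect to the original law. It therefore inherits all almost sure properties and all ergodic marginals. In particular the step can be repeated.

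**Lemma 6.** *In a 3-state, write $Q_{lm}=Q(\sigma^l,\sigma^m)$. Almost surely, $Q_{12}\ge\max(Q_{13},Q_{23},q_{\min})$ implies $Q_{13}=Q_{23}$.*

*Proof.* Pass to an ergodic component, where the overlaps are constant, and fix $r>Q_{12}$. By duplication produce $k$ copies of $\sigma^1$, and then $k$ copies of $\sigma^2$, with all overlaps at most $r$.

Let $u$ and $v$ be the averages of $\sigma_B$ over the two groups. Then $\mathbb Eu^2$ and $\mathbb Ev^2$ are at most $r+2/k$, while $\mathbb Euv=Q_{12}$. Hence

$$(Q_{13}-Q_{23})^2=\big(\mathbb E(u-v)\sigma^3_B\big)^2\le2(r-Q_{12})+4/k .$$

Let $k\to\infty$ and $r\downarrow Q_{12}$. ∎

The next result is what fixes the response. We write $\sigma^0$ for the configuration at the waiting time, so that $(\omega,\sigma^0)$ has law $K$. We fix the configuration $\gamma$ that Lemma 5 attaches to $K$, and put $M_B=\mathbb E[\gamma_B|\omega,\sigma^0]$.

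**Proposition 7.** *Let $(\omega,\sigma^0,\sigma)$ be any 2-state with first marginal $K$, and let $Q=Q(\sigma^0,\sigma)$. Then*

$$\mathbb E\sigma_BM_B=\mathbb E\int\min(Q,u)\,P(du).\tag{12}$$

*Proof.* Sample $\gamma$ independently of $\sigma$, given $(\omega,\sigma^0)$. This gives a 3-state. By (11), $\tilde Q=Q(\sigma^0,\gamma)$ has law $P$ and is independent of $(\omega,\sigma^0,\sigma)$. It suffices to show that $Q(\sigma,\gamma)=\min(Q,\tilde Q)$ almost surely.

We work in an ergodic component of $(\omega,\sigma^0,\sigma)$, where $Q$ is a constant, and keep the same conditional law for $\gamma$. Since $\tilde Q\ge q_{\min}$, Lemma 6 shows that the two smallest of the three overlaps are equal. This proves the claim when $\tilde Q\neq Q$.

Ties occur only if $Q$ is an atom of $P$. In that case we must exclude $Q(\sigma,\gamma)>Q$. Let $\delta$ be the probability of this event.

Duplicate $\sigma$ with $r=Q$. We get replicas $\sigma^1,\dots,\sigma^k$ with mutual overlaps at most $Q$, and by ergodicity each has the same joint law with $(\omega,\sigma^0)$ as $\sigma$. Now sample $\gamma$ given $(\omega,\sigma^0)$. Each event $Q(\sigma^j,\gamma)>Q$ has probability $\delta$. These events are disjoint by Lemma 6. So $k\delta\le1$ for all $k$, and $\delta=0$. ∎

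## 5. Computation of the Parisi Order Parameter

From now on $Y=(\omega,\sigma^0,\zeta)$, $\eta=\beta h$ and $\nu=\beta\varepsilon$. For an invariant law of $(Y,\sigma)$ put

$$C=\mathbb E\sigma^0_B\sigma_B,\qquad R=\eta^{-1}\mathbb E\zeta_B\sigma_B .$$

For the dynamics, $R=T\chi$.

### 5.1 An exact formula for the response

Suppose that a test function $f(Y)$ depends on $g_B$ and $\zeta_B$ only through $a_Bg_B+\eta\zeta_B$. Then $\eta^{-1}\partial f/\partial\zeta_B=a_B^{-1}\partial_Bf$. Integrate by parts in $\zeta_B$ in the usual way, and in $g_B$ by (8). The derivatives cancel, leaving

$$\eta^{-1}\mathbb E\zeta_Bf=\mathbb E\,a_B^{-1}g_Bf-\mathbb Ef\,(\sigma^0_B-M_B).$$

By density in $L^2$, this holds for all bounded measurable $f$ with the same dependence. Taking $f=\mathbb E[\sigma_B|Y]$, we find

$$R=\mathbb E\,a_B^{-1}g_B\sigma_B-C+\mathbb E\sigma_BM_B .\tag{13}$$

This holds for the dynamics at every time and every $h\neq0$. It also holds for the finite volume Gibbs measures used below, and hence for their limits.

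Consider a sequence of laws obeying (13), and suppose that it converges to a law in which $(\sigma^0,\sigma)$ is a 2-state. By (7), the first term of (13) tends to $1-\int uP(du)$. The last term converges to (12), since $M_B$ is a fixed bounded function of $Y$. Using $u+Q-\min(Q,u)=\max(Q,u)$, we conclude that

$$(C,R)\longrightarrow\big(\mathbb EQ,\ \mathbb ES(Q)\big).\tag{14}$$

### 5.2 The free energy gained from the two fields

Fix $x\in[0,1)$ and put $q_0=q(x)$, which belongs to the support of $P$. The function $S(q)+xq$ is concave and 1-Lipschitz on $[-1,1]$. Its maximum is attained at $q_0$ and equals

$$G(x)=1-\int_x^1q(u)\,du .$$

We introduce an auxiliary penalty that holds the local overlap near $q_0$. For a probed set $B$, let $V_B=(Q_W(\sigma^0,\sigma)-q_0)^2$, with the window translated along with $B$. Define

$$\Psi(\eta,\nu,\lambda)=\lim_\Lambda\frac1{|\mathcal B||\Lambda|}\,\mathbb E\log\Big\langle\exp\sum_B\big(\eta\zeta_B\sigma_B+\nu\sigma^0_B\sigma_B-\lambda V_B\big)\Big\rangle_\Lambda .$$

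The limit exists because cutting $\Lambda$ into cubes costs only surface terms, and it is convex. By (6), every invariant law that is Gibbs given $Y$ for these parameters provides a subgradient $(\eta R,\,C,\,-V)$ of $\Psi$, where $V=\mathbb EV_B$.

**Proposition 8.** *As $s\downarrow0$, $\ \Psi(\sqrt s,\,xs/2,\,0)=\tfrac s2\,G(x)+o(s)$.*

*Proof.* For each value of the parameters, choose a limit of the corresponding finite volume Gibbs measures. It obeys (13). Also $0\le R\le1$, since integration by parts in $\zeta_B$ expresses $R$ as an average of $1-\langle\sigma_B\rangle^2$.

As the parameters tend to zero, all limit points of these laws are 2-states by Lemma 3(b). So (14) applies along subsequences. Moreover, the subgradient property gives

$$\Psi(\sqrt s,xs/2,\lambda)-\Psi(0,0,\lambda)=\frac12\int_0^s(R+xC)\,ds',\tag{15}$$

where $R$ and $C$ are evaluated at $(\sqrt{s'},xs'/2,\lambda)$.

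*Upper bound.* Take $\lambda=0$. By (14), every limit point of $R+xC$ as $s'\to0$ has the form $\mathbb E[S(Q)+xQ]$, which is at most $G(x)$.

*Lower bound.* Fix $\delta\in(0,1)$, and condition the pair $(\sigma^0,\gamma)$ on the event $|Q(\sigma^0,\gamma)-q_0|<\delta$. By (11) this gives a 2-state with first marginal $K$. Choose $W$ so large that $V\le2\delta^2$ in this state. Then (6) gives

$$\Psi(0,0,\lambda)\ge-2\delta^2\lambda\qquad(\lambda\ge0).$$

Take $\lambda=s/\delta$. For $s'\le s$, the subgradient inequality in $\lambda$ and (15) give

$$\lambda V\le\Psi(\sqrt{s'},xs'/2,0)-\Psi(\sqrt{s'},xs'/2,\lambda)\le2s+2\delta^2\lambda .$$

Thus $V\le4\delta$ along the whole integration path.

Now let $s\to0$ with $\delta$ and $W$ fixed. In any limiting 2-state, $Q$ is the conditional expectation of $Q_W$ given the invariant events. Hence $\mathbb E(Q-q_0)^2\le4\delta$. By (14) and the Lipschitz bound,

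$$R+xC\ge G(x)-2\sqrt\delta-o(1),$$

uniformly in $s'\le s$. Since the penalty is nonnegative, (15) yields

$$\Psi(\sqrt s,xs/2,0)\ge\Psi(\sqrt s,xs/2,s/\delta)\ge-2\delta s+\frac s2\big(G(x)-2\sqrt\delta-o(1)\big).$$

Let $\delta\downarrow0$. ∎

### 5.3 Proof of Theorem 1

Put $s=\eta^2$ and $\Psi_s(u,v)=s^{-1}\Psi(\sqrt s\,u,\,sv,\,0)$. The choice $\varepsilon=x\beta h^2/2$ means $\nu=xs/2$.

By Lemma 4, every long time limit of the dynamics is Gibbs given $Y$ in the presence of (3). Hence $(T\chi_h,C_h)$ is a subgradient of the convex function $\Psi_s$ at $(1,x/2)$.

By Proposition 8, near this point,

$$\Psi_s(u,v)\longrightarrow\frac{u^2}2\,G\!\left(\frac{2v}{u^2}\right)\qquad(s\to0).$$

At a continuity point of $q(\cdot)$ the limit is differentiable, with gradient

$$\big(G(x)-xG'(x),\ G'(x)\big)=\big(S(q(x)),\ q(x)\big).$$

Subgradients of pointwise convergent convex functions converge to the gradient of the limit wherever it exists. This proves the first claim.

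For $\varepsilon=0$, apply the same argument to $\Psi_s(u,0)\to u^2G(0)/2$. It gives $T\chi_h\to G(0)=1-\int qP(dq)$. ∎

## 6. The Fluctuation-Dissipation curve at all times

We now prove Theorem 2. It suffices to consider sequences along which $h,\varepsilon\to0$ and $t$ converges in $[0,\infty]$.

Suppose first that $t\to\infty$. By Lemma 4, every limit law of $(\sigma^0,\sigma(t_w+t))$ is a 2-state. So (14) gives (5). Since $S$ is concave, $\mathbb ES(Q)\le S(\mathbb EQ)$, as required in (4).

Suppose next that $t$ has a finite limit. By locality we may evaluate the right-hand side of (13) with the unperturbed dynamics. Evolving $\sigma^0$ with this dynamics preserves the law of $(\omega,\sigma^0,\gamma)$. The first and last terms of (13) are therefore $1-\int uP(du)$ and $\int uP(du)$. Hence $T\chi=1-C$.

It remains to show that $C(t)\ge q_{\max}$ at $h=\varepsilon=0$. Condition $(\sigma^0,\gamma)$ on the event $Q(\sigma^0,\gamma)>q_{\max}-\delta$. By (11) and symmetry, this 2-state has both marginals equal to $K$. It is preserved when the two replicas evolve independently.

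Let $f_B(\omega,\sigma)$ be the expectation of $\sigma_B$ after a time $t/2$, starting from $\sigma$. By the Cauchy-Schwarz inequality and reversibility,

$$q_{\max}-\delta\le\mathbb Ef_B(\omega,\sigma^0)f_B(\omega,\gamma)\le\mathbb Ef_B(\omega,\sigma^0)^2=C(t).$$

Let $\delta\downarrow0$. ∎

Formula (5) identifies the distance from the static curve as $S(\mathbb EQ)-\mathbb ES(Q)$. It is caused only by differences in the overlap between large regions of the sample. It vanishes exactly when $Q$ stays in an interval on which $S$ is affine. By Theorem 1, the memory field removes this difference and attains the bound (4).

We can also interpret the two quantities compared in [1]. Let $q^{\rm dyn}_{\rm EA}=\lim_{t\to\infty}C(t)$ at $h=\varepsilon=0$; this limit exists by reversibility. Let $q^{\rm droplet}_{\rm EA}=\lim_{h\to0}(1-T\chi_h)$ at $\varepsilon=0$. Our results give

$$q^{\rm droplet}_{\rm EA}=\int_0^1q(x)\,dx\ \le\ \lim_{x\uparrow1}q(x)=q_{\max}\ \le\ q^{\rm dyn}_{\rm EA}.\tag{16}$$

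The distribution $P$ is nontrivial if and only if the *first* inequality is strict. A gap between the outer terms, which is what [1] reports, could also come from the second inequality. That would correspond to a dynamically frozen state, a possibility left open in [7]. The protocol of Theorem 1 avoids this ambiguity: $P$ is nontrivial exactly when the limiting autocorrelation depends on $x$.

## 7. CONCLUSIONS

We have proved that the whole equilibrium overlap distribution of a finite dimensional spin glass can be computed from its out of equilibrium autocorrelation. The ratio $x=2T\varepsilon/h^2$ of two weak fields selects the point $q(x)$ of the Parisi function, and the response measured in the same run gives $S(q(x))$. For any weak fields, with or without the memory term, the FD curve is an average of the static curve over local overlaps and so cannot lie above it. No aging ansatz, factorization hypothesis or assumption about pure states is used.

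The results have three limitations. First, they concern the model with fixed, arbitrarily weak multi-spin couplings, for almost every choice of amplitudes, and $P$ is the window overlap distribution of that same model. Passing to the strict nearest neighbour model requires the continuity of $P$ as $a\to0$. This is a purely static question, which we have not settled. Second, the limit $t_w\to\infty$ is taken before $h\to0$, so we do not treat infinitesimal fields at finite age. Third, the theorems show how to measure $P$, but do not decide whether it is trivial in three dimensions or give its critical exponents.
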